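\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\GG}{\mathbb G}\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}\newcommand{\MM}{\mathbb M}\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}\newcommand{\Ent}{\mathsf H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
\newcommand{\simc}{\mathrm{sc}}\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\SL}{SL}\DeclareMath‍Operator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
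\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Non-maximal tori and special points]{Adelic periods of non-maximal tori,
effective ergodicity, and equidistribution of special points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann hypothesis for Hecke $L$-functions, we show that adelic orbits of
elliptic reductive subgroups of a semisimple group, in particular of tori of any dimension,
equidistribute unless they lie in an intermediate orbit of small discriminant. We need no
maximality, splitting or entropy assumption, and the error term is almost a power saving.
Under the same hypothesis we deduce the equidistribution conjecture for Galois orbits of
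special points on every Shimura variety, and the mixing conjecture for CM points in all
orders. For semisimple subgroups the main theorem is unconditional.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
Integer points on spheres, closed geodesics and Galois conjugates of CM points are all
described by adelic orbits of algebraic tori. For forms of $\SL_2$ the distribution of
these orbits was studied by Linnik \cite{Li}, who needed a fixed split prime, and by Duke
\cite{Du}, who did not. Far more general equidistribution conjectures are due to Clozel and
Ullmo \cite{CU}, Zhang \cite{Zh}, and Michel and Venkatesh \cite{MV}.

These conjectures are one of the main reasons for studying measures invariant under higher
rank diagonalizable groups. The classification theorems of \cite{EKL,ELj,EL} have led to
many cases of them, see \cite{ELMV,AES,AEW,Kh,KWY}. This approach has three limitations.
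The tori must split at fixed places. Almost every ergodic component of a limit measure must
be shown to have positive entropy. Finally, the classification itself usually requires a
maximal torus or a joining.

Einsiedler and Lindenstrauss \cite{EL} removed the third limitation for forms of $\SL_2^k$.
For $\SL_2$ over a number field they also removed the second, provided the acting group is
an adelic one whose number of elements of logarithmic height at most $t$ grows exponentially
in $t$. A sequence of tori with varying splitting fields need not leave any such group in
the limit. Under the Riemann hypothesis, however, each individual torus has this growth
from a very small scale on. We therefore work with one orbit at a time and take no limit.
This removes all three limitations, for every semisimple ambient group.

Two other lines of work are close to ours. Orbits of semisimple subgroups are treated in
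\cite{MS,GO} and, with polynomial rates, in \cite{EMV,EMMV,ELMW}. For tori in a product of
two quaternionic groups, methods based on moments of $L$-functions avoid fixed split primes
\cite{BB,BBK,BBR}. The first two of these papers assume the Riemann hypothesis for
automorphic $L$-functions and save a power of a logarithm.

\subsection{Statement of the main result}
By GRH we mean the Riemann hypothesis for the $L$-functions of Hecke characters of number
fields.

Let $\GG\le\SL_d$ be a connected, simply connected, semisimple $\Q$-group with Lie algebra
$\fg$. For a $\Q$-group $\HH$ write $[\HH]=\HH(\Q)\backslash\HH(\A)$, and let $m_{[\GG]}$ be
the invariant probability measure on $[\GG]$. For connected reductive $\HH$ let
$\HH^{\simc}$ be the simply connected cover of its derived group.

\begin{definition}
A connected reductive $\Q$-subgroup $\HH\le\GG$ is \emph{elliptic} if it lies in no proper
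parabolic $\Q$-subgroup. It has \emph{type at most $n$} if, over $\overline\Q$, a maximal
torus of $\HH$ is generated by cocharacters whose weights on $\overline\Q{}^d$ lie in
$[-n,n]$.
\end{definition}

If $[\GG]$ is compact then every connected $\Q$-subgroup is elliptic. Bounding the type
amounts to confining $\HH$ to finitely many conjugacy classes over $\overline\Q$. This is
automatic for semisimple subgroups, for maximal tori, and for the tori attached to the
special points of a given Shimura variety.

\begin{definition}
Let $\HH$ be elliptic with connected centre $\bS$, and let $g\in\GG(\A)$. A probability
measure on $[\HH]g\subseteq[\GG]$ is an \emph{$(\HH,g)$-period of exponent $m$} if it is
invariant under $g^{-1}\HH^{\simc}(\A)g$ and under $g^{-1}z^mg$ for all $z\in\bS(\A)$.
\end{definition}

The uniform measure on $[\HH]g$ is a period of exponent $1$. Larger exponents allow much
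smaller orbits, such as a coset of the $m$-th powers in a class group. We need these to
handle Galois orbits.

For connected reductive $\MM\le\GG$ let $\Pi_\MM\in\End(\fg)$ be the orthogonal projection
onto $\Lie\MM$ with respect to the Killing form. The \emph{discriminant} is
\begin{equation}\label{eq:disc}
 \disc(\MM,g)=\prod_v\max\bigl(1,\|\Ad(g_v)^{-1}\Pi_\MM\Ad(g_v)\|_v\bigr),
\end{equation}
where $v$ runs over the places of $\Q$. Let $\Delta(\HH,g)$ be the infimum of
$\disc(\MM,g)$ over the connected $\Q$-groups $\MM$ with $\HH\le\MM\lneq\GG$ and
$\MM=[\MM,\MM]\HH$. It measures the obvious obstruction to equidistribution, namely that a
period is supported on each of the sets $[\MM]g$.

Let $K(N)\le\GG(\A_f)$ be the principal congruence subgroup of level $N$. Fix a left
invariant Riemannian metric on $\GG(\R)$, and for a function $f$ on $[\GG]$ put
\[
 \|f\|_{\Lip}=\sup|f|+\sup_{x,\ h\in\GG(\R)\setminus\{1\}}
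 \frac{|f(xh)-f(x)|}{\operatorname{dist}(h,1)}.
\]
We write $\mu(f)$ for $\int f\,d\mu$.

\begin{theorem}[Equidistribution of reductive periods]\label{thm:main}
Given $\GG$, $n$, $m$ and $N_0$, there are $A$ and $\Delta_0$ with the following property.
Let $\HH\lneq\GG$ be elliptic of type at most $n$, let $\mu$ be an $(\HH,g)$-period of
exponent $m$, and suppose $\Delta=\Delta(\HH,g)\ge\Delta_0$. Assume either GRH or that
$\HH$ is semisimple. Then every $K(N_0)$-invariant function $f$ on $[\GG]$ satisfies
\[
 \bigl|\mu(f)-m_{[\GG]}(f)\bigr|\le
 \exp\Bigl(-\frac{\log\Delta}{(\log\log\Delta)^A}\Bigr)\|f\|_{\Lip}.
\]
\end{theorem}

The main case is that of a torus, and there the theorem is conditional. GRH enters only
through the prime ideal theorem \eqref{eq:grh} for the splitting field of the centre. For
semisimple $\HH$ the rate is weaker than those of \cite{EMMV,ELMW}, but $\HH$ need not be
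maximal and $[\GG]$ need not be compact.

\subsection{Special points}
A sequence of special points on a Shimura variety is \emph{strict} if every proper special
subvariety contains only finitely many of its terms. The Andr\'e--Oort conjecture says that
a strict sequence is Zariski dense. It was proved under GRH in \cite{KY,UY} and
unconditionally in \cite{PST}. The equidistribution conjecture of \cite{Zh} is the
following stronger statement.

\begin{theorem}[Galois orbits of special points]\label{thm:special}
Assume GRH. Let $Y$ be a connected component of a Shimura variety, defined over a number
field $F$, and let $(y_j)$ be a strict sequence of special points of $Y$. Let $F_j/F$ be
extensions of bounded degree. Then the uniform probability measures on the sets
$\Gal(\overline\Q/F_j)y_j$ converge to the natural probability measure on $Y(\mathbb C)$.
\end{theorem}

This applies, for instance, to the moduli space of principally polarized abelian varieties
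of any dimension. We know of no earlier proof in that case, even under GRH, once the
dimension exceeds one. For products of modular curves it was proved by Khayutin \cite{Kh},
assuming two fixed split primes and a zero-free region.

\subsection{Joint Linnik problems}
Let $Y(1)$ be the modular surface. The case $r=2$ of the next statement is the mixing
conjecture of \cite{MV} for CM points.

\begin{corollary}[Mixing of all orders]\label{cor:mix}
Assume GRH and fix $r\ge2$. For an imaginary quadratic order $\mathcal O$ and
$\mathfrak s_1,\dots,\mathfrak s_r\in\Pic\mathcal O$, let $N$ be the least norm of an
integral ideal in one of the classes $\mathfrak s_i\mathfrak s_j^{-1}$, $i\ne j$. As
$N\to\infty$, the points
$(\mathbb C/\mathfrak a\mathfrak s_1,\dots,\mathbb C/\mathfrak a\mathfrak s_r)$ with
$\mathfrak a\in\Pic\mathcal O$ equidistribute in $Y(1)^r$.
\end{corollary}

Orbits of the following shape underlie the problems studied in \cite{AES,BB,BBR}.

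\begin{corollary}[Simultaneous equidistribution]\label{cor:joint}
Assume GRH. Fix pairwise non-isomorphic quaternion algebras $B_1,\dots,B_r$ over $\Q$ and
nonzero integers $k_1,\dots,k_r$, and let $\GG=\prod_i\SL_1(B_i)$. Embed a quadratic field
in each $B_i$, and let $\TT\le\GG$ be the image of its norm one torus under
$t\mapsto(t^{k_1},\dots,t^{k_r})$. Then Theorem~\ref{thm:main} holds for $\TT$ with $\Delta$
replaced by $\min_i\disc(\TT_i,g_i)$, where $\TT_i$ and $g_i$ are the projections to the
$i$-th factor.
\end{corollary}

\subsection{Outline of the proofs}
Suppose for simplicity that $\HH$ is a torus of discriminant $D$ with no intermediate group
of small discriminant, and put $\ell=\log\log D$.

\subsubsection{Generic points of small level}
Under GRH, the split primes of size about $(\log D)^3$ make the class group of $\HH$ into an
expander, as in \cite{JMV}. An average over all these primes is useless for us, because its
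level is far larger than $D$. Instead we pick $k$ of them and average over their $2^k$
subproducts, a device going back to Erd\H os and R\'enyi \cite{ER}. This gives an ergodic
theorem with error $e^{-ck}$ whose averages have level only $e^{Ck\ell}$.

\subsubsection{Almost invariance}
Fix one more split prime $p$. If two generic points agree to this level away from $p$, then
their displacement at $p$ almost preserves $\mu$. This is an effective form of the way
ergodicity of a commuting subgroup is used by Katok and Spatzier \cite{KS}; compare also
\cite{EMV}. The error is so small that the whole group $I$ generated by these displacements
almost preserves $\mu$.

\subsubsection{Entropy}
Let $a$ be a diagonal element at $p$ that preserves $\mu$. Conditioning on the data away
from $p$ costs little entropy along a long $a$-orbit. So $I$ accounts for nearly all the
entropy of $a$. It follows that a certain $I$-invariant lattice $\fn\subset\fg(\Q_p)$ has
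few possible positions relative to the rational structure.

\subsubsection{Using the arithmeticity}
As in \cite[\S8]{EL}, the torus has so many elements of small height that two of them
return a point to the same position. This gives a rational element of small height that
stabilizes $\fn$. The algebra spanned by all such elements is normalized by $\HH$, hence by
$\GG$. This forces $\fn$ and $I$ to be large, and property $(\tau)$ finishes the proof. No
measure classification theorem is used.

\section{Preliminaries and notation}

Implied constants, the word ``bounded'', and the positive constants $C,c$ refer only to
$\GG$, $n$, $m$ and $N_0$. The values of $C$ and $c$ may change from line to line. We
assume $n\ge d$. A coroot has weights of size less than $d$, so every connected semisimple
subgroup has type at most $n$.

\subsection{The space}
We use the lattice $\fg(\Z)=\fg\cap\operatorname{Mat}_d(\Z)$ to define norms at the finite
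places. For $h\in\GG(\Q_v)$ let $\|h\|$ be the larger of the operator norms of $h^{\pm1}$.
Let $K_q=\GG(\Q_q)\cap\SL_d(\Z_q)$, with principal congruence subgroups $K_q(q^s)$, and let
$B_\rho$ be the $\rho$-ball about the identity in $\GG(\R)$. Elements act on functions by
$(bF)(x)=F(xb)$. The height of a rational matrix $\Pi$ is
$\Ht(\Pi)=\prod_v\max(1,\|\Pi\|_v)$.

Fix a compact right $K(1)$-invariant set $\mathcal K\subset\GG(\A_f)$ with
$\GG(\A)=\GG(\Q)(\GG(\R)\times\mathcal K)$. We have $k_q\in K_q$ for all $k\in\mathcal K$
and all large $q$. A \emph{lift} of $x\in[\GG]$ is a representative
$\tilde x=(h,k)\in\GG(\R)\times\mathcal K$. Put $\hgt(x)=1+\min\|h\|$, the minimum taken
over all lifts. Two lifts differ by a rational matrix with bounded denominators, so $x$ has
$O(t^C)$ lifts with $\|h\|\le t$.

Let $\HH$ be elliptic. By the Borel--Tits theorem every connected $\Q$-group $\MM$ between
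$\HH$ and $\GG$ is reductive, hence elliptic, and its connected centre is anisotropic. A
lift of $x\in[\HH]g$ has the form $\tilde x=\gamma tg$ with $\gamma\in\GG(\Q)$ and
$t\in\HH(\A)$. We put $\MM_{\tilde x}=\gamma\MM\gamma^{-1}$. Then
$\tilde x^{-1}\MM_{\tilde x}\tilde x=g^{-1}\MM g$ at every place, and so
\begin{equation}\label{eq:discht}
 \bigl|\log\disc(\MM,g)-\log\Ht(\Pi_{\MM_{\tilde x}})\bigr|\le C\log(2\|h\|).
\end{equation}

\subsection{Subgroups of bounded type}
Over $\overline\Q$, a maximal torus of $\GG$ has finitely many subtori of type at most $n$.
The connected centre of $\HH$ is cut out of a maximal torus of $\HH$ by roots of $\GG$. A
reductive group has finitely many conjugacy classes of connected semisimple subgroups
\cite{Ri}. Hence the subgroups of type at most $n$ form finitely many conjugacy classes.

Let $D_v$ be the factor at $v$ in $\disc(\HH,g)$, and write $d\lambda\in\fg$ for the
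derivative of a cocharacter $\lambda$.

\begin{lemma}\label{lem:type}
There is a constant $q_0$ such that the following hold for every $\HH$ of type at most $n$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $q>q_0$ and $D_q=1$, then $g_q^{-1}\HH g_q$ is the generic fibre of a closed
reductive subgroup scheme $H_q$ of $\SL_d$ over $\Z_q$. We call such a prime \emph{good}.
\item If $\lambda$ is a central cocharacter of $\HH$ over $\overline\Q_v$ with bounded
weights, then $\|\Ad(g_v)^{-1}d\lambda\|_v\ll D_v^C$, with implied constant $1$ for primes
$v>q_0$.
\item If $\HH$ is normal in a connected reductive $\Q$-group $\MM\le\GG$, then
$\Ht(\Pi_\HH)\ll\Ht(\Pi_\MM)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection $\Pi_\HH$ is fixed by $\HH$ and by its centralizer, so its $\GG$-orbit is
closed by Luna's criterion \cite{Lu}. The projections of all subgroups of type at most $n$
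therefore form a closed $\Q$-subvariety $\mathcal V\subset\End(\fg)$ with finitely many
orbits. The subgroups themselves form a closed reductive subgroup scheme of
$\SL_d\times\mathcal V$. Spreading it out over the integers, with finitely many primes
inverted, gives (i).

The pairs $(\Pi_\HH,d\lambda)$ form a finite cover of $\mathcal V$. So the coordinates of
$d\lambda$ are integral over $\Q[\mathcal V]$, which gives (ii).

For (iii), consider the variety of pairs $(\Pi,\Pi')$ with $\Pi\in\mathcal V$, $\Pi'$
idempotent, and the image of $\Pi$ an ideal in the image of $\Pi'$. Its fibre over
$\Pi'=\Pi_\MM$ is finite. By elimination theory, each coordinate of a point in a finite
fibre is a root of a nonzero polynomial whose coefficients come from a fixed finite list of
polynomials in $\Pi'$. This bounds the height.
\end{proof}

We also note a fact about tori. Let $\varphi$ be a surjective $\Q$-homomorphism between
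tori of bounded dimension, and suppose that its image on cocharacter lattices has bounded
index. Then there are a $\Q$-homomorphism $\psi$ and a bounded $m_1\ge1$ with
\begin{equation}\label{eq:section}
 \varphi(\psi(z))=z^{m_1}.
\end{equation}
Indeed, lift multiplication by the index to a map of lattices, and sum its boundedly many
Galois conjugates.

\subsection{Basic periods and admissible primes}\label{sec:basic}
Let $\HH$ be elliptic of type at most $n$, and let $E$ be the splitting field of its
connected centre $\bS$. Choose a basis $\lambda_1,\dots,\lambda_r$ of the cocharacters of
$\bS$ with bounded weights, and define
\[
 \iota_i:\A_E^\times\to\bS(\A),\qquad \iota_i(z)=N_{E/\Q}\bigl(\lambda_i(z)\bigr)^m.
\]
As $\bS$ is anisotropic, $\iota_i$ is trivial on the ideles of $\Q$. So the images of the
$\iota_i$ generate a compact subgroup $\mathcal C\le[\bS]$. The \emph{basic period} attached
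to $(\HH,g)$ is the image of the invariant probability measure under
\[
 [\HH^{\simc}]\times\mathcal C\to[\GG],\qquad (t,z)\mapsto tzg.
\]
The images of $\HH^{\simc}(\A)$ and of the $\iota_i$ generate a normal subgroup of $\HH(\A)$
whose orbits on $[\HH]$ are closed and have finite volume. Hence every $(\HH,g)$-period of
exponent $m$ is an average of basic periods attached to pairs $(\HH,tg)$ with
$t\in\HH(\A)$. Replacing $g$ by $tg$ does not change $\disc(\MM,g)$ for any $\MM\ge\HH$.

\emph{Until \S\ref{sec:induction}, $\mu$ is the basic period attached to $(\HH,g)$, and
$D=\disc(\HH,g)$ is large.} We put
\[
 \ell=\log\log D,\qquad P=(\log D)^3.
\]

The product of the primes that are not good is $O(D)$. The field $E$ has bounded degree and
is unramified at good primes, so its discriminant is at most $D^C$. Let $\chi$ be a unitary
Hecke character of $E$, trivial on the diagonal $\R_{>0}$, with analytic conductor at most
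$D^C$. Under GRH \cite[Thm.~5.15]{IK},
\begin{equation}\label{eq:grh}
 \sum_{t<N\fq\le2t}\chi(\fq)\log N\fq=1_{\chi=1}\,t+O\bigl(t^{1/2}\log t\,\log(tD)\bigr).
\end{equation}
The error is $o(t)$ for $t\ge P$. Call a prime \emph{admissible} if it is good and splits
completely in $E$. Then $(t,2t]$ contains $\gg t/\log t$ admissible primes for every
$t\ge P$. If $\HH$ is semisimple then $E=\Q$, this count is unconditional, and
\eqref{eq:grh} is not needed.

Call a cocharacter $\lambda$ of $H_q$ over $\Z_q$ \emph{standard} if its weights are bounded
and $\lambda(\Q_q^\times)$ preserves $\mu$.

\begin{lemma}\label{lem:cochar}
Let $q\ge P$ be admissible.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The $\Z_q$-module $\Lie H_q$ is spanned by the derivatives of at most $d^2$ standard
cocharacters.
\item Given at most $d^2$ proper normal subgroups of the generic fibre of $H_q$, some
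standard cocharacter factors through none of them.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H_q$ is quasi-split and its connected centre is split. Let $\lambda_0$ be the sum
of the positive coroots for a Borel pair over $\Z_q$. It lifts to the simply connected
cover. A prime of $E$ above $q$ turns $m\lambda_1,\dots,m\lambda_r$ into central
cocharacters of $H_q$. These $r+1$ cocharacters are standard and commute, and no proper
normal subgroup contains them all. A suitable combination with bounded coefficients gives
(ii).

For (i), conjugate their derivatives by $H_q^{\simc}(\Z_q)$ and take the span modulo $q$.
It is stable under unipotent elements. As $q$ is large it is also stable under their
logarithms, so it is an ideal. It contains the centre and an element with nonzero component
in each simple factor, so it is everything. Now apply Nakayama's lemma.
\end{proof}

\subsection{Property $(\tau)$}
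We use Clozel's theorem \cite{Cl} in the following uniform form; see \cite{GMO} and
\cite[\S4]{EMMV}. Let $\LL$ be a simply connected semisimple $\Q$-group of dimension less
than $d^2$ with a reductive model over $\Z_q$. Let $\lambda$ be a cocharacter of this model
that is nontrivial in every simple factor over $\Q_q$. Suppose $F_1,F_2\in L^2([\LL])$ have
mean zero and are invariant under the principal congruence subgroup of level $q^e$ in
$\LL(\Z_q)$, where $e\ge0$. Then for $j\ge0$
\begin{equation}\label{eq:tau}
 |\langle\lambda(q)^jF_1,F_2\rangle|\ll q^{Ce-\tau j}\|F_1\|\,\|F_2\|,
\end{equation}
where $\tau>0$ and the constants depend only on $d$.

\section{Effective ergodicity}

\subsection{A spectral gap}
\begin{proposition}\label{prop:gap}
Let $N\le D$, and let $F$ be a bounded $K(N)$-invariant measurable function on $[\GG]$ with
values in a finite dimensional Hilbert space. Then there are a place $v$, either infinite or
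prime to $N$, and an element $b\in\GG(\Q_v)$ preserving $\mu$ such that
\[
 \|b\|\le e^{C\ell},\qquad \|bF-F\|^2_{L^2(\mu)}\ge c\Var_\mu F.
\]
\end{proposition}

\begin{proof}
Subtract the mean and pull $F$ back to $[\HH^{\simc}]\times\mathcal C$. Write $F=F_0+F_1$,
where $F_1$ is the average over the first factor. Translations respect this orthogonal
decomposition, so it is enough to treat the larger of the two terms.

For $F_0$ take an admissible $q\in(P,2P]$ not dividing $N$, and let $\lambda_0$ be as in
the proof of Lemma~\ref{lem:cochar}. By \eqref{eq:tau} with $e=0$, a bounded power $b$ of
$\lambda_0(q)$ satisfies $\|bF_0-F_0\|\ge\|F_0\|$.

Now let $\chi$ be a character of $\mathcal C$ that occurs in $F_1$. It is nontrivial, so
some $\chi_i=\chi\circ\iota_i$ is a nontrivial Hecke character. A cocharacter $\lambda$ with
bounded weights satisfies $\lambda(z)-1=\sum_k(z^k-1)\pi_k$, where the projections $\pi_k$
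are fixed rational polynomials in $d\lambda$. So Lemma~\ref{lem:type}(i) and (ii) have two
consequences. First, $g^{-1}\iota_i(z)g\in K(N)$ for all finite unit ideles $z$ that are
congruent to $1$ modulo a suitable integer of size at most $D^C$. Thus the conductor of
$\chi_i$ has norm at most $D^C$. Second, $\|g_\infty^{-1}\iota_i(e^y)g_\infty\|\le2$ for all
$y$ in the ball of radius $D^{-C}$ in $E\otimes\R$.

If the average of $|\chi_i(e^y)-1|^2$ over this ball is less than $1$, then the archimedean
parameters of $\chi_i$ are $O(D^C)$, and \eqref{eq:grh} applies. In that case, average
$|\chi_i(\fq)-1|^2$ with weights $\log N\fq$ over the prime ideals above admissible primes
$q\in(P,2P]$ with $q\nmid N$. The result is $2+o(1)$.

Choose $b=g^{-1}\iota_i(z)g$ at random as follows. The index $i$ is uniform. With equal
probabilities, $z$ is either $e^y$ or the uniformizer $q\in E_\fq$, distributed as above.
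The law of $b$ does not depend on $\chi$, and the expectation of $|\chi(\iota_i(z))-1|^2$ is
at least $1/(2r)$. By Parseval's identity some $b$ has
$\|bF_1-F_1\|^2\ge\|F_1\|^2/(2r)$.
\end{proof}

\subsection{Generic points of small level}
For a prime $p\nmid N$ let $K^p(N)$ be the part of $K(N)$ away from $p$.

\begin{proposition}\label{prop:generic}
Let $p\nmid2N_0$ be prime, let $s\ge1$, and suppose $p^s\le Q\le\exp(\ell^{-3/2}\log D)$.
Let $\mathcal F$ be a set of at most $Q$ functions on $[\GG]$ that have bounded Lipschitz
norm and are $K(N_0p^s)$-invariant. Assume $u\mathcal F=\mathcal F$ for all $u\in K_p$.
Then there are a set $X'$ with $\mu(X')\ge1-1/Q$ and an integer $N\le Q^{C\ell}$ prime to
$p$ with the following property. If $u\in K_p$, $\kappa\in B_{1/N}\times K^p(N)$, and both
$x$ and $x\kappa u$ lie in $X'$, then
\begin{equation}\label{eq:almost}
 |\mu(uF)-\mu(F)|\le3/Q\qquad\text{for all }F\in\mathcal F.
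\end{equation}
\end{proposition}

\begin{proof}
Start with the vector valued function $\mathbf F_0=(F-\mu(F))_{F\in\mathcal F}$. Given
$\mathbf F_{i-1}$, take $b_i$ from Proposition~\ref{prop:gap} and put
$\mathbf F_i=\frac12(1+b_i)\mathbf F_{i-1}$. Then
\[
 \|\mathbf F_i\|^2=\|\mathbf F_{i-1}\|^2-\tfrac14\|b_i\mathbf F_{i-1}-\mathbf F_{i-1}\|^2
 \le(1-c)\|\mathbf F_{i-1}\|^2.
\]
After $k\ll\log Q$ steps we have $\|\mathbf F_k\|^2\le Q^{-3}$. Each step multiplies the
level by an integer of size at most $e^{C\ell}$. So the levels stay below $Q^{C\ell}\le D$,
and the proposition does apply at each step. All the levels are divisible by $p$, so the
$b_i$ commute with $K_p$.

Write $\mathsf A=2^{-k}(1+b_k)\cdots(1+b_1)$. Let $X'$ be the set of $x$ such that
$|\mathsf AF(x)-\mu(F)|\le1/Q$ for all $F\in\mathcal F$. By Chebyshev's inequality,
$\mu(X')\ge1-1/Q$.

As $\prod_i\|b_i\|\le Q^{C\ell}$, we can choose $N\le Q^{C\ell}$ prime to $p$ such that
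\[
 b^{-1}\bigl(B_{1/N}\times K^p(N)\bigr)b\subseteq B_{c/Q}\times K^p(N_0)
\]
for each of the $2^k$ words $b$ in $\mathsf A$. Then
$|\mathsf AF(x\kappa)-\mathsf AF(x)|\le1/Q$ for all $F\in\mathcal F$. Since
$\mathsf AF(x\kappa u)=\mathsf A(uF)(x\kappa)$, this gives \eqref{eq:almost}.
\end{proof}

\section{Successive minima and non-divergence}

Let $V$ be $\fg$ or $\End(\fg)$, with a Euclidean norm on $V(\R)$. In the second case we
take a Hilbert--Schmidt norm, which is submultiplicative. Let $\Omega$ be a group with
$NV(\widehat\Z)\le\Omega\le V(\widehat\Z)$, where $N\le D$. A representative $y\in\GG(\A)$
of $x\in[\GG]$ defines the lattice
\[
 \Lambda_y=V(\Q)\cap y_f\Omega,\qquad\text{with norm }v\mapsto\|y_\infty^{-1}v\|.
\]
Let $\phi_1(x)\le\phi_2(x)\le\cdots$ be the logarithms of its successive minima, and let
$m_j$ be a median of $\phi_j$ with respect to $\mu$.

\begin{lemma}[Concentration]\label{lem:conc}
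For $t\ge0$ we have $\mu\{|\phi_j-m_j|>t\}\ll e^{-ct/\ell}$.
\end{lemma}

\begin{proof}
This is the argument of Gromov and Milman \cite{GM}. Let $\pi(t)=\mu\{\phi_j>m_j+t\}$ and
$F=\min(1,\max(0,\phi_j-m_j-t)/s)$. Since $F$ vanishes on at least half of the space,
$\Var_\mu F\ge\frac12\mu(F^2)\ge\frac12\pi(t+s)$. The element $b$ of
Proposition~\ref{prop:gap} changes $\phi_j$ by $O(\ell)$, so
$\|bF-F\|^2\ll(\ell/s)^2\pi(t)$. With $s=C\ell$ we get $\pi(t+s)\le\frac12\pi(t)$. The lower
tail is treated in the same way.
\end{proof}

\begin{lemma}[Gaps come from invariant subspaces]\label{lem:sub}
Suppose $\beta=m_{i+1}-m_i\ge\sqrt{\log D}$. Then the following holds for all $x$ outside a
set of measure $o(1)$. If $\log\hgt(x)\le\beta\sqrt{\log D}$ and $\tilde x$ is a lift of
$x$, then the span $W$ of the first $i$ minima of $\Lambda_{\tilde x}$ is
$\HH_{\tilde x}$-invariant, and $\HH_{\tilde x}$ acts trivially on $\bigwedge^iW$.
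\end{lemma}

\begin{proof}
The claim does not depend on the lift, so we take $\tilde x=(h,k)$ with $\|h\|\le\hgt(x)$.
Let $X''$ be the set where $|\phi_j-m_j|\le\beta/4$ for all $j$. Fix an admissible
$q\in(P,2P]$ with $q\nmid N$. For each cocharacter $\lambda$ in
Lemma~\ref{lem:cochar}(i) put $b=\lambda(q)^t$, where $t=\lfloor c\beta/\ell\rfloor$. Let
$J=\lceil\log D\rceil$. By Lemma~\ref{lem:conc}, outside a set of measure
$O(Je^{-c\beta/\ell})=o(1)$ we have $xb^j\in X''$ for all these $b$ and all $|j|\le J$.

If the constant in $t$ is small enough, then an integer of size at most $e^{\beta/4}$
multiplies each of $\Lambda_{\tilde xb^j}$ and $\Lambda_{\tilde xb^{j+1}}$ into the other.
The first $i$ minima of one lattice then become vectors of the other that are shorter than
its minimum number $i+1$. So for every $|j|\le J$ the first $i$ minima of
$\Lambda_{\tilde xb^j}$ span the same space $W$. By Minkowski's theorem the covolumes of $W$
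in these lattices agree up to a factor $e^{O(\beta)}$.

Let $\omega$ generate $\bigwedge^i(W\cap\Lambda_{\tilde x})$, and put
$\omega_q=k_q^{-1}\omega$, a vector of $q$-adic norm one. The statement about covolumes says
that $\|b^{\pm J}\omega_q\|_q\le e^{O(\beta)}$. Hence the components of $\omega_q$ of
nonzero $\lambda$-weight have norm at most $q^{-tJ}e^{O(\beta)}\le e^{-cJ\beta}$. The same
bound then holds for $d\lambda\cdot\omega_q$. By Lemma~\ref{lem:cochar}(i),
\[
 \|Y\omega\|_q\le e^{-cJ\beta}\qquad\text{for all }Y\in\Lie\HH_{\tilde x}\cap\fg(\Z).
\]
By \eqref{eq:discht}, $\Lie\HH_{\tilde x}$ is spanned by integral vectors $Y$ of size at
most $(D\hgt(x))^C$. For these, $Y\omega$ is a rational vector with bounded denominators and
size at most $(D\hgt(x))^C\le\exp(C\beta\sqrt{\log D})$. The product formula gives
$Y\omega=0$.
\end{proof}

\begin{proposition}[Non-divergence]\label{prop:nondiv}
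For $t\ge C\sqrt{\log D}$ we have $\mu\{\log\hgt>t\}\ll e^{-ct/\ell}$.
\end{proposition}

\begin{proof}
Take $V=\fg$ and $\Omega=\fg(\widehat\Z)$. Then $\sum_j\phi_j=O(1)$, and reduction theory
\cite{Bo} gives $\log\hgt\ll1+\max_j|\phi_j|$. Let $\beta=m_{i+1}-m_i$ be the largest gap
between consecutive medians. By Lemma~\ref{lem:conc} we have $\sum_jm_j=O(\ell)$, so
$|m_j|\ll\beta+\ell$ for all $j$. It is therefore enough to show that $\beta<\sqrt{\log D}$.

Suppose not. Then Lemma~\ref{lem:sub} applies to most $x$. It gives a nonzero vector
$\omega\in\bigwedge^i\fg(\Q)$ with bounded denominators that is fixed by $\HH_{\tilde x}$
and satisfies $\|h^{-1}\omega\|\le e^{-c\beta}$. Fix homogeneous rational generators, of
positive degree, of the ring of $\GG$-invariant polynomials on $\bigwedge^i\fg$. Their
values at $\omega$ are tiny and have bounded denominators, so they vanish. Thus $\omega$ is
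unstable. By Kempf's theorem \cite{Ke} its stabilizer lies in a proper parabolic
$\Q$-subgroup, which is impossible as $\HH$ is elliptic.
\end{proof}

\section{Entropy and almost invariance}

Fix a $K(N_0)$-invariant function $f$ with $\|f\|_{\Lip}\le1$. Let $\delta>0$ be a small
constant, to be chosen in \S\ref{sec:mixing}, and let $B$ be large in terms of $\delta$.
The constants $C,c$ do not depend on $\delta$ or $B$, while $D$ is large in terms of both.

\subsection{Choosing an intermediate group}\label{sec:M}
For $0\le i\le d^2$ define $T_i$ by $\log T_i=\ell^{-2-B(d^2-i)}\log D$. Consider the least
dimension of a connected $\Q$-group that lies between $\HH$ and $\GG$ and has discriminant
at most $T_i$. (The group $\GG$ always qualifies.) This dimension is the same for two
consecutive values of $i$. So there are $T=T_i$ with $i<d^2$, and $\MM\ge\HH$ with
$\disc(\MM,g)\le T$, such that
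\begin{equation}\label{eq:minimal}
 \disc(\MM',g)>T^{\ell^B}\quad\text{for every connected $\Q$-group $\MM'$ with }
 \HH\le\MM'\lneq\MM.
\end{equation}
As $T<D$ we have $\MM\ne\HH$. By Proposition~\ref{prop:nondiv},
\begin{equation}\label{eq:tail}
 \mu\{\hgt>T\}\ll T^{-c/\ell}.
\end{equation}

Let $\LL$ be the product of those $\Q$-simple factors of $[\MM,\MM]$ that $\HH$ does not
centralize. Then $\LL\HH$ is normal in $\MM$. It has type at most $n$, because a maximal
torus of it is generated by a maximal torus of $\HH$ and coroots of $\LL$. Apply
Lemma~\ref{lem:type}(iii) and \eqref{eq:discht} at a point of height at most $T$. This gives
$\disc(\LL\HH,g)\le T^C$, and \eqref{eq:minimal} implies
\[
 \MM=\LL\HH,\qquad \LL=[\MM,\MM].
\]
Since $\HH$ is defined over $\Q$, it centralizes no simple factor of $\LL$ over any
extension field. By Lemma~\ref{lem:cochar}(ii), for every admissible $q\ge P$ we can choose
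a standard cocharacter $\lambda^{(q)}$ that centralizes no simple factor of
$g_q^{-1}\LL g_q$ over $\Q_q$.

Fix an admissible prime $p\in(P,2P]$ that is also good for $(\MM,g)$. Put
\[
 \lambda=\lambda^{(p)},\qquad a=\lambda(p),\qquad Z=d\lambda,\qquad
 K_{[i,j]}=\bigcap_{i\le t\le j}a^tK_pa^{-t}.
\]
Let $L_p$ be the derived group of the model $M_p$, and let $\fl_p$ be its Lie algebra over
$\Z_p$. Replacing $\lambda$ by a bounded multiple, we may assume that
$\lambda=\lambda'\lambda''$, where $\lambda'$ comes from $L_p^{\simc}$ and $\lambda''$ is
central in $M_p$. Diagonalizing $\lambda$ over $\Z_p$ shows that for $w\ge1$
\begin{equation}\label{eq:bowen}
 K_p(p^{Cw})\le K_{[-w,w]},\qquad
 \Ad(k)Z\equiv Z\bmod p^w\quad\text{for }k\in K_{[-w,w]}.
\end{equation}

\subsection{Choosing a scale}
Choose $x$ at random according to $\mu$. Then choose a lift $(h,k)$ of $x$ with probability
proportional to $\|h\|^{-C_0}$, where $C_0$ is a large constant. The conditional expectation
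of $\|h\|$ given $x$ is $O(\hgt(x)^{C_0})$. By Proposition~\ref{prop:nondiv},
\begin{equation}\label{eq:logh}
 \mathbb E\log\|h\|\ll\sqrt{\log D}.
\end{equation}
We write $\Ent$ for Shannon entropy. By \eqref{eq:bowen} the nonnegative numbers
\[
 \eta(w)=\frac{\Ent(k_pK_{[0,w]})+\Ent(k_pK_{[-w,0]})}{w\log p}
\]
are bounded. Put $\nu=\lceil\ell^2\rceil$ and $w_0=\lceil\ell\log T/\log p\rceil$. There is
an $i\le C/\delta$ such that $w=\nu^iw_0$ satisfies
\begin{equation}\label{eq:stable}
 \eta(w)\le\eta(\nu w)+\delta.
\end{equation}
Fix this $w$ and put $R=p^w$. As $B$ is large,
\begin{equation}\label{eq:R}
 T^\ell\le R\le T^{\ell^{B-1}}\le\exp(\ell^{-2}\log D).
\end{equation}

\subsection{The almost invariance group}
Choose $s$ with $w\le s\ll w$ such that $K'=K_p(p^s)$ lies in $K_{[-w,w]}$. Let
$n'=[K_p:K']\le R^C$. For $\xi\in K_p/K'$, let $F_\xi(x)$ be the probability that the random
lift of $x$ has $k_p\in\xi$. This is defined for all $x\in[\GG]$. It has bounded Lipschitz
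norm, since right translation by $B_\rho$ with $\rho\le1$ changes each weight $\|h\|^{-C_0}$
by a factor $1+O(\rho)$.

Let $w_1=\lfloor cw\rfloor$, with $c$ so small that $a^{-w_1}K_p(p^w)a^{w_1}\le K_p$. Then
$f_1=a^{w_1}f$ is $K_p(p^w)$-invariant. Apply Proposition~\ref{prop:generic} to
\[
 \mathcal F=\{F_\xi:\xi\in K_p/K'\}\cup\{uf_1:u\in K_p\},\qquad Q=3(n')^2p^s\le R^C.
\]
We obtain a set $X'$ and an integer $N\le R^{C\ell}$.

Let $I\le K_p$ be the group generated by all $u$ that satisfy \eqref{eq:almost}. It contains
$K'$ and $\lambda(\Z_p^\times)$. Modulo $K'$, each element of $I$ is a product of at most
$n'$ generators. Since $\mathcal F$ is $K_p$-stable,
\begin{equation}\label{eq:I}
 |\mu(uF)-\mu(F)|\le\frac1{n'R}\qquad\text{for all }u\in I,\ F\in\mathcal F.
\end{equation}

\begin{lemma}[$I$ accounts for the entropy]\label{lem:entropy}
We have
\[
 \Ent(k_pK_{[-w,w]})\le\log[I:I\cap K_{[-w,w]}]+2\delta\log R.
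\]
\end{lemma}

\begin{proof}
Put
\[
 i^+=[I\cap K_{[-w,0]}:I\cap K_{[-w,w]}],\qquad i^-=[I\cap K_{[0,w]}:I\cap K_{[-w,w]}].
\]
Then $i^-\le[I:I\cap K_{[-w,0]}]$, so $i^+i^-\le[I:I\cap K_{[-w,w]}]$.

Partition $\GG(\R)$ into the Voronoi cells of a maximal $1/(3N)$-separated set. Let $\zeta$
record the cell of $h$ and the coset of $k$ modulo $K(N)$. By \eqref{eq:logh} we have
$\Ent(\zeta)\ll\ell\log R$.

Let $t\ge w$. Consider lifts $(h,k)$ and $(h',k')$ of points $x$ and $x'$ that have the same
values of $\zeta$ and of $k_pK_{[0,t]}$. Then $x'a^t=xa^t\kappa u$, where
\[
 \kappa\in B_{1/N}\times K^p(N),\qquad u=a^{-t}k_p^{-1}k_p'a^t\in K_{[-t,0]}.
\]
If $xa^t$ and $x'a^t$ both lie in $X'$, then $u\in I\cap K_{[-w,0]}$ by
Proposition~\ref{prop:generic}. For fixed $k_p$, the coset $k'_pK_{[0,t+w]}$ is determined
by $uK_{[-w,w]}$. So on the event $xa^t\in X'$, the values of $\zeta$ and $k_pK_{[0,t]}$
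leave at most $i^+$ possibilities for $k_pK_{[0,t+w]}$. The complementary event has
probability at most $1/Q$, and on it there are at most $R^C$ possibilities. Hence
\[
 \Ent\bigl(k_pK_{[0,t+w]}\bigm|\zeta,\ k_pK_{[0,t]}\bigr)\le\log i^++1.
\]
Summing over $t=w,2w,\dots,(\nu-1)w$ gives
\[
 \Ent(k_pK_{[0,\nu w]})\le\nu(\log i^++1)+C\ell\log R.
\]
The same argument with $a^{-1}$ bounds $\Ent(k_pK_{[-\nu w,0]})$ in terms of $i^-$. Now
\eqref{eq:stable} yields
\[
 \Ent(k_pK_{[-w,w]})\le\eta(w)\log R\le\log(i^+i^-)+2+(\delta+C/\ell)\log R.\qedhere
\]
\end{proof}

Let $\fn_0$ be the $\Z_p$-span of $\Ad(I)Z$, and put $\fn=\fn_0+p^w\fg(\Z_p)$.

\begin{lemma}[Few positions]\label{lem:few}
We have $\Ent(\Ad(k_p)\fn)\le\theta\log R$, where $\theta=C\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $r=\lceil\delta^{-1/2}\rceil$. Let $u_1,\dots,u_r$ be uniform in $I$, independent of
each other and of $k_p$, and put $\xi_i=k_pu_iK_{[-w,w]}$. By \eqref{eq:I} for the functions
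$F_\xi$, the laws of $\xi_i$ and $k_pK_{[-w,w]}$ differ by at most $1/R$ in total variation.
So their entropies differ by at most $1$. Also
$\Ent(\xi_i\mid k_p)=\log[I:I\cap K_{[-w,w]}]$. By Lemma~\ref{lem:entropy} the mutual
information of $k_p$ and $\xi_i$ is at most $3\delta\log R$. The $\xi_i$ are independent
given $k_p$, so the mutual information of $k_p$ and $(\xi_1,\dots,\xi_r)$ is at most
$3r\delta\log R$.

We claim that the vectors $\Ad(u_i)Z$ generate $\overline\fn=\fn/p^w\fg(\Z_p)$ with
probability at least $1-d^4/r$. By Nakayama's lemma we may work in the vector space
$\overline\fn/p\overline\fn$. It has a basis of at most $d^2$ vectors $\Ad(v_j)Z$ with
$v_j\in I$. Given a proper subspace and any $u\in I$, one of the vectors $\Ad(uv_j)Z$ lies
outside that subspace. So a random vector $\Ad(u)Z$ lies outside it with probability at
least $d^{-2}$. The expected number of samples needed to span is therefore at most $d^4$,
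and the claim follows from Markov's inequality.

By \eqref{eq:bowen}, $\xi_i$ determines $\Ad(k_pu_i)Z$ modulo $p^w$. Thus $\Ad(k_p)\fn$ can
be read off from $(\xi_1,\dots,\xi_r)$ with error probability at most $d^4/r$. It takes at
most $R^C$ values, so Fano's inequality gives
\[
 \Ent(\Ad(k_p)\fn)\le3r\delta\log R+\log2+(C/r)\log R.\qedhere
\]
\end{proof}

\section{The almost invariance group is large}

\begin{proposition}\label{prop:closing}
There is an integer $e$ with $1\le e\le C\theta w$ such that $p^e[\fl_p,\fn]\subseteq\fn$.
\end{proposition}

The proof occupies this section.

\subsection{An algebra of short elements}
Take $V=\End(\fg)$. Let $\Omega\le V(\widehat\Z)$ be the ring of elements whose component at
$p$ preserves $\fn$. It contains $p^wV(\widehat\Z)$, and the lattices $\Lambda_{\tilde x}$
are rings.

Put $U_0=C_1\theta\log R$, where $C_1$ is a large constant. There are fewer than $d^4$
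medians $m_j$. So for some $i\le d^4$ and $U=5^iU_0$, none of them lies in $(U,5U)$. By
Lemma~\ref{lem:conc}, for all $x$ outside a set of measure $o(1)$, no $\phi_j(x)$ lies in
$[2U,4U]$. For such $x$ the space
\[
 \mathcal E_{\tilde x}=\operatorname{span}_\Q
 \{v\in\Lambda_{\tilde x}:v\text{ has norm at most }e^{2U}\}
\]
contains the identity and every element of $\Lambda_{\tilde x}$ of norm at most $e^{4U}$. It
is therefore an algebra. Outside a further set of measure $o(1)$ it is normalized by
$\HH_{\tilde x}$. This is clear if $\mathcal E_{\tilde x}=V$, and otherwise it follows from
Lemma~\ref{lem:sub} and \eqref{eq:tail}.

\subsection{Using the growth of the acting group}
By Lemma~\ref{lem:few} and Markov's inequality, with probability at least $9/10$ the lattice
$\Ad(k_p)\fn$ belongs to a fixed set of at most $R^{10\theta}$ lattices. By \eqref{eq:logh}
we have $\|h\|\le T$ with probability $1-o(1)$. For such lifts, \eqref{eq:discht} leaves at
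most $T^C\le R^\theta$ possibilities for $\MM_{\tilde x}$.

Hence there is a set $X_1$ of measure at least $R^{-12\theta}$ whose points have the
properties of the previous subsection, and have lifts with $\|h\|\le T$ that all share the
same $\Ad(k_p)\fn$ and the same $\MM_{\tilde x}$.

There are more than $R^{12\theta}$ admissible primes $q\in(R^{13\theta},2R^{13\theta}]$, and
all of them exceed $p$. The elements $b_q=\lambda^{(q)}(q)$ preserve $\mu$, so two of the
sets $X_1b_q^{-1}$ meet. This gives two lifts $\tilde x=(h,k)$ and $\tilde x'=(h',k')$ as
above, primes $q\ne q'$, and an element $\gamma\in\GG(\Q)$ with
\begin{equation}\label{eq:return}
 \gamma\,\tilde x\,b_q^{-1}b_{q'}=\tilde x'.
\end{equation}
We have $\gamma\MM_{\tilde x}\gamma^{-1}=\MM_{\tilde x'}=\MM_{\tilde x}$, so $\gamma$
normalizes $\MM_{\tilde x}$ and its derived group $\LL_{\tilde x}$.

Now read \eqref{eq:return} one place at a time. At the real place, $\|\gamma\|\le T^2$. The
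denominators of $\gamma$ are $O((qq')^C)$. At $p$, the element
$k_p^{-1}\gamma k_p=k_p^{-1}k_p'$ lies in $K_p$ and preserves $\fn$. So a nonzero integer
multiple of $\Ad\gamma$ lies in $\Lambda_{\tilde x}$ and has norm at most $R^{C\theta}$,
where $C$ does not depend on $C_1$. Taking $C_1\ge C$, we get
$\Ad\gamma\in\mathcal E:=\mathcal E_{\tilde x}$. As $\mathcal E$ is a finite dimensional
algebra, it also contains $\Ad\gamma^{-1}$.

\subsection{Analysing the algebra}
The space $\mathcal E$ is spanned by rational matrices of height at most $R^C$. The
connected normalizer of $\mathcal E$ in $\MM_{\tilde x}$ contains $\HH_{\tilde x}$, and its
Lie algebra is defined by linear equations of height at most $R^C$. By \eqref{eq:discht},
the corresponding group between $\HH$ and $\MM$ has discriminant at most $R^C$. Comparing
\eqref{eq:minimal} with \eqref{eq:R}, we see that $\MM_{\tilde x}$ normalizes $\mathcal E$.

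It follows that
\[
 \LL_0=\{l\in\LL_{\tilde x}:\Ad l\in\mathcal E\otimes\overline\Q\}
\]
is a normal $\Q$-subgroup of $\LL_{\tilde x}$. It is normalized by $\gamma$, and it contains
$\gamma\cdot l\gamma^{-1}l^{-1}$ for every $l\in\LL_{\tilde x}$. Thus $\gamma$ acts
trivially on $\LL_{\tilde x}/\LL_0$, and hence on the ideal $\fl'$ of $\Lie\LL_{\tilde x}$
complementary to $\Lie\LL_0$.

Suppose $\fl'\ne0$. By the choice of $\lambda^{(q)}$, the space $\Ad(k_q)^{-1}\fl'(\Q_q)$
contains an eigenvector of $b_q$ whose eigenvalue is not a unit. But \eqref{eq:return} gives
$\gamma=k_q'b_qk_q^{-1}$ with $k_q,k_q'\in K_q$. So $\gamma$ changes the $q$-adic norm of a
vector in $\fl'(\Q_q)$, which is a contradiction.

Therefore $\LL_0=\LL_{\tilde x}$, and differentiating gives
$\ad(\Lie\LL_{\tilde x})\subseteq\mathcal E$. The space $\mathcal E$ has a basis in
$\Lambda_{\tilde x}$ consisting of matrices with bounded denominators and entries of size at
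most $T^Ce^{2U}\le R^{C\theta}$. The $\Z_p$-span of this basis has index at most
$R^{C\theta}$ in $\mathcal E(\Q_p)\cap V(\Z_p)$, and it preserves $\Ad(k_p)\fn$. Conjugating
by $k_p$ proves Proposition~\ref{prop:closing}. \qed

\section{Conclusion of the proof of Theorem~\ref{thm:main}}

\subsection{Equidistribution along the intermediate group}\label{sec:mixing}
For $x\in[\HH]g$ let $m_x$ be the invariant probability measure on the orbit of $x$ under
$g^{-1}\LL^{\simc}(\A)g$. Put $\mu'=\int m_x\,d\mu(x)$.

\begin{proposition}\label{prop:step}
We have $|\mu(f)-\mu'(f)|\ll T^{-c/\ell}$.
\end{proposition}

\begin{proof}
We first show that $\mu$ is almost invariant under a horospherical group. Since $p>d^2$,
Ilani's theorem \cite{Il} says that the logarithm maps every closed subgroup of the level
$p$ congruence subgroup of $\SL_d(\Z_p)$ onto a Lie algebra over $\Z_p$. The set
$\log(I\cap K_p(p))$ contains $pZ$ and is $\Ad(I)$-invariant, so it contains $p\fn_0$.

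Let $\mathfrak u\subseteq\fl_p$ be the sum of the positive weight spaces of $\lambda$. The
weights are $p$-adic units, so Proposition~\ref{prop:closing} gives
$p^e\mathfrak u=p^e[\mathfrak u,Z]\subseteq\fn$. Hence the group
$J^+=\exp(p^{e+1}\mathfrak u)$ lies in $IK_p(p^w)$. Put
\[
 F(x)=\int_{J^+}f(xua^{w_1})\,du.
\]
By \eqref{eq:I} for $f_1$, and the invariance of $\mu$ under $a$,
\begin{equation}\label{eq:Ff}
 |\mu(F)-\mu(f)|\le1/R.
\end{equation}

Next we estimate $F$ in $L^2(m_x)$. Let $J$ be the principal congruence subgroup of level
$p^{e+1}$ in $L_p^{\simc}(\Z_p)$. It factors as $J=J^+J^-$, where $J^-$ corresponds to the
nonpositive weights, so that $a^{-w_1}J^-a^{w_1}$ maps into $K_p$. Therefore $F$ is also the
average of $f_1$ over $J$. We have $f_1=\lambda'(p)^{w_1}f_2$, where
$f_2=\lambda''(p)^{w_1}f$ is $L_p^{\simc}(\Z_p)$-invariant. By \eqref{eq:tau},
\begin{equation}\label{eq:L2}
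 \|F-m_x(f_1)\|_{L^2(m_x)}\ll p^{Ce-\tau w_1}\le R^{C\theta-c_1}
\end{equation}
for a constant $c_1>0$ that does not depend on $\delta$.

To make this pointwise, let $\hgt(x)\le T$ and $\rho\le T^{-C}$. Let $\mathcal U$ be the set
of $l\in g^{-1}\LL^{\simc}(\A)g$ that have $l_p\in J$ and whose image lies in
$B_\rho\times K(N_0)$. We claim that
\begin{equation}\label{eq:volume}
 m_x(x\mathcal U)\gg(\rho\,p^{-e}T^{-1})^C.
\end{equation}
Take a lift $\tilde x$ with $\|h\|\le T$. The Tamagawa number of $\LL_{\tilde x}^{\simc}$ is
$1$ by \cite{Ko,Ch}. We compute the Tamagawa measure using the top degree form defined by
the lattice $\fl(\Z)=\Lie\LL_{\tilde x}\cap\fg(\Z)$, whose covolume is at most $T^C$.
\begin{itemize}[leftmargin=*]
\item The real place contributes at least $(\rho/T)^C$, and $p$ contributes at least
$p^{-Ce}$.
\item A large prime $q\ne p$ that is good for $(\MM,g)$ contributes
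$q^{-\dim\LL}|L_q^{\simc}(\mathbb F_q)|\ge(1-q^{-2})^d$.
\item At each remaining prime $q$, the local factor contains $\exp(q^C\fl(\Z_q))$, so it
contributes at least $q^{-C}$. The product of these primes is $O(T)$.
\end{itemize}
Finally, an element of $\GG(\Q)$ with bounded denominators that lies in $hB_{2\rho}h^{-1}$
is trivial. So the map $l\mapsto xl$ has bounded fibres on $\mathcal U$, and
\eqref{eq:volume} follows.

On $x\mathcal U$ the function $F$ differs from $F(x)$ by at most $\rho$. By \eqref{eq:L2},
\eqref{eq:volume} and \eqref{eq:R},
\[
 |F(x)-m_x(f_1)|\ll\rho+\rho^{-C}R^{C\theta-c_1}.
\]
We now fix $\delta$ so small that $C\theta\le c_1/2$ here, and take $\rho$ to be a small
negative power of $R$. The right hand side is then $O(R^{-c})$. Integrating with the help of
\eqref{eq:tail} gives $|\mu(F)-\mu'(f_1)|\ll T^{-c/\ell}$. The element $a$ preserves $\mu$
and normalizes $g^{-1}\LL^{\simc}(\A)g$, so $\mu'(f_1)=\mu'(f)$. Together with
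\eqref{eq:Ff}, this proves the proposition.
\end{proof}

\subsection{The induction}\label{sec:induction}
We prove Theorem~\ref{thm:main} by downward induction on $\dim\HH$, for all exponents $m$ at
once. By \S\ref{sec:basic} it is enough to treat a basic period $\mu$. Here
$D\ge\Delta\ge\Delta_0$, and $\log T\ge\ell^{-2-Bd^2}\log D$. So for $A$ and $\Delta_0$
large, the error in Proposition~\ref{prop:step} is at most half of the one we claim.

We check that $\mu'$ is an $(\MM,g)$-period of bounded exponent. It is supported on
$[\MM]g$. It is invariant under $g^{-1}\LL^{\simc}(\A)g$, and under $g^{-1}z^{m[E:\Q]}g$ for
$z\in\bS(\A)$. Let $\bS'$ be the connected centre of $\MM$. The map $\bS\to\MM/\LL$ is
surjective. Up to conjugacy over $\overline\Q$, there are finitely many possibilities for
the pair formed by $\bS$ and a maximal torus of $\LL$ that commutes with it. So
\eqref{eq:section} gives a homomorphism $\psi:\bS'\to\bS$ and a bounded $m_1$ such that
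$z\mapsto z^{m_1}\psi(z)^{-1}$ maps $\bS'$ into $\LL$. A bounded power of this homomorphism
lifts to $\LL^{\simc}$. Hence $\mu'$ is invariant under $g^{-1}z^{m'}g$ for all
$z\in\bS'(\A)$, with $m'$ bounded.

If $\MM=\GG$, then $\mu'=m_{[\GG]}$ because $\GG$ is simply connected. Otherwise $\MM$ is
elliptic of type at most $n$, with $\dim\MM>\dim\HH$ and $\Delta(\MM,g)\ge\Delta(\HH,g)$.
If $\HH$ is semisimple then so is $\MM$. The induction hypothesis applies to $\mu'$, and the
theorem follows after increasing $A$ and $\Delta_0$. \qed

\section{Arithmetic applications}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
We use the reciprocity law and the conjugation theorem for Shimura varieties
\cite[Ch.~II]{Mi}. In particular, Galois conjugates of special subvarieties are special, and
conjugate special points have isomorphic Mumford--Tate tori.

Let $(\GG_1,\mathcal X)$ be the Shimura datum and $K_1$ the level. After a Hecke
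translation, $Y$ is the image of $\mathcal X^+\times\{1\}$. Put $\GG=\GG_1^{\simc}$ and fix
$\sigma_0\in\mathcal X^+$. By strong approximation, $y\mapsto[y_\infty\sigma_0,y_f]$ defines
a map $\pi:[\GG]\to Y(\mathbb C)$. It is $K(N_0)$-invariant for some $N_0$, and it sends
$m_{[\GG]}$ to the natural probability measure.

Let $E_j$ be the Galois closure of the compositum of $F_j$ and the splitting field of the
Mumford--Tate torus of $y_j$. Its degree is bounded. Let $y=[\sigma,1]$ be any conjugate of
$y_j$ over $F_j$. An idele $z\in\A_{E_j}^\times$ acts on it by
$y\mapsto[\sigma,\mathrm r(z)_f]$, where $\mathrm r:\Res_{E_j/\Q}\GG_m\to\GG_1$ is the norm
of the Hodge cocharacter of $\sigma$, up to a sign convention.

Let $\bS_1$ be the connected centre of $\GG_1$. For a fixed integer $m_0$, the homomorphism
$\mathrm r^{m_0}$ lifts through the isogeny $\GG\times\bS_1\to\GG_1$. Call the first
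component of the lift $\iota$. As $\bS_1$ has finite class number, we can choose $m_0$ so
that the second component acts trivially on the Shimura variety. So the Galois orbit of
$y_j$ is a disjoint union of sets of the form
\begin{equation}\label{eq:piece}
 \{[\sigma,\iota(z)_f]:z\in\A_{E_j}^\times\}.
\end{equation}
A special subvariety has finitely many conjugates, so replacing each $y_j$ by a conjugate
keeps the sequence strict. It is therefore enough to show that the sets \eqref{eq:piece}
attached to $y_j=[\sigma_j,1]$ equidistribute.

Let $\TT_j\le\GG$ be the image of $\iota$. It is generated by cocharacters from finitely
many conjugacy classes, so its type is bounded. Its centralizer in $\GG(\R)$ fixes
$\sigma_j$ and is therefore compact, so $\TT_j$ is elliptic. By \eqref{eq:section}, the
group $\iota(\A_{E_j}^\times)$ contains all $m$-th powers in $\TT_j(\A)$ for some fixed $m$.
Write $\sigma_j=g_j\sigma_0$ with $g_j\in\GG(\R)$. Then the uniform measure on
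\eqref{eq:piece} is the image under $\pi$ of a $(\TT_j,g_j)$-period of exponent $m$. By
Theorem~\ref{thm:main}, it remains to show that $\Delta(\TT_j,g_j)\to\infty$.

Suppose not. Along a subsequence there are proper subgroups $\MM_j=[\MM_j,\MM_j]\TT_j$ of
bounded discriminant. As in \S\ref{sec:M}, they have bounded type. So the $\Pi_{\MM_j}$ are
rational points with bounded denominators on the finitely many closed orbits that make up
$\mathcal V$. By the theorem of Borel and Harish-Chandra \cite[Thm.~6.9]{BH}, they lie in
finitely many orbits of $\GG(\Q)\cap K(N_0)$. Changing the representatives $\sigma_j$ and
passing to a subsequence, we may assume that $\MM_j=\MM$ is fixed.

Each $\sigma_j$ then factors through the image of $\MM\times\bS_1$ in $\GG_1$. The points of
$\mathcal X^+$ with this property form finitely many $\MM(\R)^\circ$-orbits, and the image
of each orbit is a special subvariety \cite[\S2]{Mo}. Suppose one of these orbits were open.
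Since $\Lie\MM$ is stable under the Cartan involution at a point of the orbit, it would
contain every noncompact simple factor of $\fg(\R)$. But $\GG$ has no $\Q$-factor with
compact real points, so this would force $\MM=\GG$. Thus infinitely many $y_j$ lie in one
proper special subvariety, contrary to strictness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
The points in question form one Galois orbit over the quadratic field. A proper special
subvariety of $Y(1)^r$ either has a constant CM coordinate, or imposes an isogeny of fixed
degree between two coordinates. The number $N$ is the least degree of an isogeny between two
coordinates, and $N\to\infty$ forces the discriminant of $\mathcal O$ to tend to infinity.
So the sequence is strict, and Theorem~\ref{thm:special} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:joint}]
The torus $\TT$ is elliptic and has bounded type. By Goursat's lemma, a connected semisimple
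$\Q$-subgroup of $\GG$ is a product of some of the factors. Let $\MM=[\MM,\MM]\TT$ be a
proper subgroup, and let $i$ belong to the set $\Sigma$ of factors missing from $[\MM,\MM]$.
The $i$-th diagonal block of $\Pi_\MM$ is $k_i^2(\sum_{j\in\Sigma}k_j^2)^{-1}\Pi_{\TT_i}$.
Hence $\Delta(\TT,g)\gg\min_i\disc(\TT_i,g_i)$.
\end{proof}

\end{document}
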